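# On the densities at which a planar convex body can float in every position

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ulam's floating body problem in the plane is treated through the spectral theory of the periodic focusing Zakharov–Shabat operator. An explicit sequence $\zeta_1,\zeta_2,\dots$ is attached to each density other than $1/2$, and three results are proved: (i) if a convex body other than a disc floats in every position, then some $\zeta_j$ lies within an explicit distance, of order $j^{-3}$, of an integer; (ii) this distance is optimal up to an absolute constant; (iii) for more than 85% of all densities the disc is the only convex solution, although these densities form a nowhere dense set. The same criterion gives rigidity for all perimetral densities with denominators from 3 to 8, and for an infinite family of further rational ones.

## 1. Introduction

This paper concerns the planar case of Problem 19 of the Scottish Book [11]. Let $K\subset\mathbb R^2$ be a convex body of area $|K|$, regarded as the cross-section of a homogeneous log of relative density $\rho\in(0,1)$. In each direction there is a water line which cuts off a submerged cap of area
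$$A=\rho|K|.$$
The body *floats in every position* if the line through the centroids of $K$ and of the cap is always perpendicular to the water line. Ulam asked whether such a body must be round. The densities $\rho$ and $1-\rho$ are equivalent, and outside the historical discussion we take $\rho<1/2$. All the caps of a floating body contain the same fraction $\sigma$ of the perimeter, called the *perimetral density*. No smoothness or symmetry of $K$ is assumed.

In 1938 Auerbach [4] found non-circular convex solutions for $\rho=1/2$, bounded by Zindler curves. Ryabogin [13] later found counterexamples of density $1/2$ in all higher dimensions, while Montejano [12] gave a positive answer in the limiting case of density zero. In the plane, the disc has an infinitesimal deformation of order $k\ge2$ exactly when $\tan k\pi\sigma=k\tan\pi\sigma$ [14, 15]. Wegner [15, 16] constructed solutions that bifurcate from the disc at these values.

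Rigidity has been established for a few rational values of $\sigma$, by studying the inscribed polygon formed by consecutive water lines. The values $1/3$, $1/4$, $1/5$ and $2/5$ are treated by Bracho, Montejano and Oliveros [7, 8]; see also [14] and, for the pentagonal case, [1]. In 2026 Asipchuk, Kosmakov and Zatitskii added $\sigma=1/6$ [2] and, for centrally symmetric bodies, $\sigma=1/8$ and $3/8$ [3]. Since $\sigma$ depends on the unknown body, these theorems do not answer Ulam's question for a prescribed $\rho$. We know of no $\rho\in(0,1)$ for which the answer had been shown to be positive.

Our method comes from the study of the periodic focusing Zakharov–Shabat (ZS) operator by Biondini, Oregero and Tovbis [5]. For potentials that are merely bounded, they count the zeros of the Floquet discriminant and of its derivative by Rouché's theorem, and they exclude closed spectral curves by the maximum principle. They conclude that all but finitely many spectral bands are "spines" attached to the real axis. The connection with floating bodies is provided by Bor, Levi, Perline and Tabachnikov [6]: the passage from one end of the water line to the other is a Darboux transformation of the ZS system.

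We apply the argument of [5] to a discriminant attached to a single cap. Convexity makes the count exact, so the whole spectrum is identified without any smallness assumption. A conformal map in the spirit of Marchenko and Ostrovskii [10] then compares this spectrum with that of the closed boundary, and each spine produces an integer.

Section 2 sets up the spectral problem, and Section 3 describes its spectrum. The main results on floating bodies are stated in Section 4. All proofs are collected in Section 5, and Section 6 contains examples. Some elementary inequalities are placed in the Appendix.

## 2. Preliminaries

Identify $\mathbb R^2$ with $\mathbb C$ and scale $K$ to have perimeter $2\pi$. Let $\gamma(x)$ be the counterclockwise arclength parametrization of its boundary, with $\gamma'=e^{i\theta}$. Put $h=\pi\sigma$, and write $\langle\cdot\rangle$ for the mean over a period. Throughout Sections 2 and 3, $K$ floats in every position with $\rho<1/2$.

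**Lemma 2.1** (cf. [4, 14]). *There are $b>0$ and Lipschitz functions $\varphi,\alpha$, with $0<\alpha<\pi$, such that*
$$\gamma(x+h)-\gamma(x-h)=2be^{i\varphi(x)},\quad \theta(x\pm h)=\varphi(x)\pm\alpha(x),\quad b\varphi'=\sin\alpha,\quad|\alpha'|\le\varphi'.\tag{2.1}$$
*In particular, the curvature $\kappa=\theta'$ is bounded. If $s(x)=\frac12(\alpha(x)+\alpha(x-2h))$ and $\alpha_0=\min\alpha$, then*
$$s<\tfrac\pi2,\quad\langle\alpha\rangle=\langle s\rangle=h,\quad\sin\alpha_0\le b,\quad h\cos\alpha_0\le b,\quad h^2/b^2\le1+h^2.\tag{2.2}$$

Let $\sigma_1,\sigma_3$ be the usual Pauli matrices, $J=\sigma_3\sigma_1$ and $E(t)=e^{tJ/2}$. The ZS system with potential $\kappa/2$ and spectral parameter $w/2$ is
$$v'=Uv,\qquad U(x;w)=\tfrac12\big(-iw\sigma_3+\kappa(x)J\big).\tag{2.3}$$
Denote by $\Phi(x;w)$ its transfer matrix from $x-h$ to $x+h$, and by $M(x;w)$ its monodromy matrix based at $x-h$. Since $\kappa$ is bounded, [5, Lemmas 6.1 and 6.2 and their proofs] give
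$$\Phi=e^{-ihw\sigma_3}+o\big(e^{h|\operatorname{Im}w|}\big),\qquad|w|\to\infty.\tag{2.4}$$
Define the Darboux matrix $D$ and the *cap matrix* $B$ by
$$D=E(\alpha)(I-ibw\sigma_3)E(\alpha)=\cos\alpha\,I+\sin\alpha\,J-ibw\sigma_3,\qquad B=(\operatorname{adj}D)\,\Phi,$$
where $\operatorname{adj}$ denotes the adjugate. Set
$$\tau=\tfrac12\operatorname{tr}B,\qquad r=\sqrt{\det B}=\sqrt{1+b^2w^2},\qquad F=\tau^2/r^2.$$

**Lemma 2.2.** *We have $B'=[U(x-h),B]$, and $B$ commutes with $M$. The discriminant $\tau(w)$ is independent of $x$, entire, even, and real on both axes. As $w\to0$,*
$$B/r=I+\tfrac12Aw^2J+O(w^3),\qquad -M=I+\tfrac12|K|w^2J+O(w^3).\tag{2.5}$$

## 3. General properties of the spectrum of a cap

The results of this section are proved in Section 5.2. Let $\mathcal Q$ be the open first quadrant, and put $\xi_j=(j+\frac12)\pi$. The first lemma is an analogue of [5, Lemma 3.9] in which every zero is accounted for.

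**Lemma 3.1.** *The zeros of $\tau$ are simple. They are $\pm z_j$, with $0<z_1<z_2<\cdots$, and $\pm i\nu$, with $\nu>1/b$. As a function of $w^2$, the critical points of $F$ other than its zeros are simple. They correspond to $w=0$, to one point $i\eta_*$ with $0<\eta_*<1/b$, and to one point $w_j$ in each interval $(z_j,z_{j+1})$. Moreover,*
$$F(w_j)=\cos^2g_j,\qquad0\le g_j<\pi/2,\qquad g_j^2\le1.5\,h^2.$$

Thus $F(i\eta)$ decreases from $1$ on $(0,\eta_*)$ and increases to $+\infty$ on $(\eta_*,1/b)$. Let $\eta_0$ be the point of the latter interval where it equals $1$.

**Theorem 3.2.** *The set $\Gamma=\{w\in\mathcal Q:F(w)\in[0,1]\}$ consists of the following disjoint analytic arcs:*

- *an arc $S_0$ from $i\eta_*$ to $i\nu$, on which $F<1$;*
- *for each $j\ge1$ with $g_j>0$, a bounded spine $S_j$ issuing from $w_j$, along which $F$ increases to $1$.*

*These arcs lie in a horizontal strip, and each bounded set meets only finitely many of them.*

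The domain $\Omega=\mathcal Q\setminus\bigcup_{j\ge1}S_j$ is simply connected, and $F\ne1$ there. By (2.5), $B$ has an eigenvalue $re^{i\beta}$ with $\beta$ analytic in $\Omega$ and $\beta\sim Aw^2/2$ at $0$. Boundary values on the two sides of a spine are always distinguished.

**Theorem 3.3.** *There are $a\in(0,\pi/2)$ and a conformal map $X:\Omega\to\mathcal Q$ such that*
$$\beta=X-\arctan(X/c),\qquad c=a\cot a\in(0,1).\tag{3.1}$$
*The map sends $0,\ i\eta_0,\ i/b,\ \infty$ to $a,\ 0,\ ic,\ \infty$. The two sides of $S_j$ form the real interval $I_j$ on which $t=\beta-j\pi$ runs through $[-g_j,g_j]$. The values $t$ and $-t$ correspond to the same point of $S_j$.*

We write $X_j$ for the positive value of $X$ at which $\beta=j\pi$. A trace formula limits the total size of the spines.

**Lemma 3.4.** *We have $a\le\sqrt3\,h$ and $\sum_jg_j^2<\pi$.*

If $Bv=re^{i\beta}v$ with $w\in\Omega$, then $v$ is also an eigenvector of $M$. Write $Mv=e^{i\pi p}v$, with $p$ analytic in $\Omega$ and $p\to1$ as $w\to0$. The last result of this section says that $p$ is almost linear in $X$.

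**Theorem 3.5.** *The function $Z(X)=hp-X$ is continuous on $\overline{\mathcal Q}$ and analytic at $a$. If $g_j>0$, then $p(X_j)$ is an integer. Also,*
$$h=a+Z(a),\qquad\pi\rho=(a-\sin a\cos a)\,\frac{1+Z(a)/a}{1+Z'(a)}.\tag{3.2}$$
*If $K$ is not a disc, then some $g_j$ is positive. Let $\ell$ be the first such index, and put $m=5.6\,h^2c/\xi_\ell^3$ and $\varepsilon=0.32\,m/\xi_\ell$. Then $\varepsilon\le0.009\,c$ and*
$$|Z(X_\ell)|\le0.77\,m,\qquad|Z(a)|\le\varepsilon a,\qquad|Z'(a)-Z(a)/a|\le0.68\,\varepsilon.\tag{3.3}$$

## 4. Densities of non-circular floating bodies

For $0<H<\pi/2$ and $j\ge1$, let $\zeta_j(H)$ be the positive root of
$$H\zeta-\arctan(\zeta\tan H)=j\pi,$$
and define
$$\delta_j(H)=\frac{H^2\cot H}{(2j+1)^3},\qquad\varrho(H)=\frac{H-\sin H\cos H}{\pi}.$$
The function $\varrho$ increases from $0$ to $1/2$, and we put $h_\rho=\varrho^{-1}(\rho)$. For a disc, $h_\rho=h$.

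**Theorem 4.1.** *Suppose that a convex body other than a disc floats in every position, with density $\rho<1/2$ and perimetral density $\sigma$. Then there are integers $j\ge1$ and $k$ such that*
$$|\zeta_j(H)-k|\le2\delta_j(H)\tag{4.1}$$
*both for $H=\pi\sigma$ and for $H=h_\rho$.*

Up to a constant factor, the right side cannot be reduced in any range of $j$ or $H$.

**Theorem 4.2.** *There is an absolute constant $c_0>0$ with the following property. If*
$$0<\zeta_j(H)-k\le c_0\,\delta_j(H)$$
*for some integers $j\ge1$ and $k$, then there is a non-circular, analytic, strictly convex body that floats in every position with perimetral density $H/\pi$. There is also one with density $\varrho(H)$.*

The bodies in Theorem 4.2 are Wegner's. What the theorem adds is a uniform estimate of the densities they attain. We do not determine the best constants in these two theorems.

Let $\mathcal N$ be the set of $\rho\in(0,1/2)$ at which some non-circular convex body floats in every position.

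**Corollary 4.3.** *The set $\mathcal N$ has outer measure less than $0.075$ and contains an open dense subset of $(0,1/2)$. As $\rho_0\to0$, the outer measure of $\mathcal N\cap(0,\rho_0)$ lies between two positive multiples of $\rho_0^{4/3}$. In particular, Ulam's question for planar convex bodies has a positive answer on a set of densities in $(0,1)$ of measure greater than $0.85$.*

When $H/\pi$ is rational, a single inequality can exclude all the conditions (4.1).

**Corollary 4.4.** *Let $H=\pi n/q<\pi/2$, where $n,q$ are positive integers, not necessarily coprime, and $q$ is even. If*
$$n\cot H\,\Big(\frac1{4.49}+\frac{2H^2}{27}\Big)<1,\tag{4.2}$$
*then the disc is the only convex body that floats in every position with perimetral density $n/q$. It is also the only one with density $\varrho(H)$.*

## 5. Proofs

### 5.1 Proofs: Preliminaries

*Proof of Lemma 2.1.* Parametrize the water lines by their direction $e^{i\varphi}$, with the cap on the right. They cross the boundary transversally, so their endpoints are Lipschitz in $\varphi$. Since the area of the cap is constant, the midpoint of the chord moves along the chord. The centroid of the cap has velocity $L^3e^{i\varphi}/(12A)$, where $L$ is the length of the chord.

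With the origin at the centroid of $K$, equilibrium says that the centroid of the cap is $-iR(\varphi)e^{i\varphi}$ with $R$ real. Differentiating gives $R'=0$ and $R=L^3/(12A)$. Hence $L=2b$ is constant.

Write the velocity of the midpoint as $b\cot\alpha\,e^{i\varphi}$. The endpoints then have velocities $be^{i(\varphi\pm\alpha)}/\sin\alpha$. Their speeds agree, so the arc between them has constant length $2h$, and the identities in (2.1) follow. Convexity means that $\varphi\pm\alpha$ are nondecreasing, which gives $|\alpha'|\le\varphi'$.

Two consecutive chords meet at the interior angle $\pi-2s$, which is positive because $2A<|K|$. Hence $\alpha_0\le\alpha\le\pi-\alpha_0$ and $b=\langle\sin\alpha\rangle\ge\sin\alpha_0$. Since $\langle\kappa\rangle=1$, we have $\langle\alpha\rangle=h$. Projecting an arc with $\alpha=\alpha_0$ on its chord gives $b\ge h\cos\alpha_0$. The two bounds on $b$ imply $1\le b^2+b^2/h^2$. ∎

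*Proof of Lemma 2.2.* By (2.1), $\kappa(x\pm h)=b^{-1}\sin\alpha\pm\alpha'$. Substitution gives $D'=U(x+h)D-DU(x-h)$, and $\Phi$ satisfies the same equation. This yields the equation for $B$. Since $B$ is periodic, it commutes with $M$. Conjugation by $J$ changes $w$ to $-w$, and all the matrices are real for imaginary $w$. The assertions about $\tau$ follow.

On the arc of the cap, substitute $v=E(\vartheta)u$ with $\vartheta=\theta-\varphi(x)$. Then
$$u'=-\tfrac{iw}2(\cos\vartheta\,\sigma_3+\sin\vartheta\,\sigma_1)u.$$
Two Picard iterations give the transfer matrix
$$\tilde\Phi=I-ibw\sigma_3-\tfrac12b^2w^2I+\tfrac12Aw^2J+O(w^3).$$
Since $B=E(-\alpha)(I+ibw\sigma_3)\tilde\Phi E(\alpha)$, the first expansion in (2.5) follows. The same computation on the closed curve, with $E(2\pi)=-I$, gives the second. ∎

### 5.2 Proofs: General properties of the spectrum of a cap

*Proof of Lemma 3.1.* For real $w$, the matrices $\Phi$, $D/r$ and $B/r$ lie in $SU(2)$, which we give the bi-invariant distance of the unit sphere $S^3$. The distance between two transfer matrices is at most the integral of the norm of the difference of their coefficients. If $B/r$ is at distance $d$ from $(-1)^jI$, then $(-1)^j\tau/r=\cos d$. We look for increasing points at which $d<\pi/2$. As $\tau$ does not depend on $x$, a different cap may be used at each point.

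*First test.* Choose $x$ with $\alpha(x)=\alpha_0$. The potential has integral $\alpha_0<\pi/2$ over this cap, so it is below the Klaus–Shaw threshold [9]. In particular, $\Phi$ is within distance $\alpha_0$ of $e^{-ihw\sigma_3}$. The matrix $D/r$ is at distance $\psi$ from $e^{-i\chi\sigma_3}$, where
$$\sin\psi=\frac{\sin\alpha_0}{r},\qquad\chi=\arctan\frac{bw}{\cos\alpha_0}.$$
Let $\hat w_j>0$ solve $hw-\chi=j\pi$. Then $j\pi<h\hat w_j<\xi_j$, and at this point $d\le\alpha_0+\psi$. By (2.2), $\chi\ge\arctan hw$, so $h\hat w_j\ge4.49$. Also $\tan\psi\le1/w$. Hence
$$\alpha_0+\psi\le(1+1/4.49)\,h.\tag{5.1}$$
The test succeeds, meaning $\alpha_0+\psi<\pi/2$, exactly when $r(\hat w_j)>\tan\alpha_0$. It can therefore fail only on a finite initial set of indices.

Suppose that it fails at $j$. Then $\alpha_0>\pi/4$ and $\hat w_j^2\le(\tan^2\alpha_0-1)/\sin^2\alpha_0<\tan^2\alpha_0$. Consequently
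$$\xi_j\le h\hat w_j+\frac{\cot\alpha_0}{\hat w_j}<h\Big(\tan\alpha_0+\frac{\cot\alpha_0}\pi\Big)<h\sec\alpha_0.\tag{5.2}$$
The last step uses $\sec\alpha_0-\tan\alpha_0=\cot\alpha_0/(1+\csc\alpha_0)$ and $1+\sqrt2<\pi$.

*Second test.* Choose $x$ with $s(x)=h$. Substitute $v(y)=E(\alpha(y-h))u$ in (2.3), and use $\varphi(y-h)$ as the independent variable. On the cap this variable runs through an interval of length $2s=2h$, and
$$\frac{du}{d\varphi}=\tfrac12\big(rN-ibw\cot\alpha\,\sigma_3\big)u,\qquad N=\frac{J-ibw\sigma_1}r,\qquad N^2=-I.\tag{5.3}$$
If $\Psi$ is the transfer matrix of (5.3), then $B$ is conjugate by a rotation to
$$E(-2h)(I+ibw\sigma_3)\Psi.\tag{5.4}$$
The matrix $\Psi$ is within $hbw\cot\alpha_0$ of $e^{hrN}$, and $E(-2h)$ is at distance $\pi/2-h$ from $-J$. Moreover, $-J(I+ibw\sigma_3)/r=e^{-\pi N/2}$. At the point $w>0$ where $hr=\xi_j$, we therefore have
$$d\le\pi/2-h+hbw\cot\alpha_0.$$
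If (5.2) holds, then $r<\sec\alpha_0$, that is, $bw<\tan\alpha_0$. So $d<\pi/2$, and the second test succeeds whenever the first fails. In that case $w^2\le(r^2-1)/\sin^2\alpha_0<r^2$, whence $w<\xi_j/h<\hat w_{j+1}$. The chosen test points thus increase with $j$.

*Zeros.* Since $\tau(0)=1$, there are at least $n$ zeros in $(0,\xi_n/h)$. At $w=i/b$, the system (5.3) is real and upper triangular, so $\Psi_{22}>0$. Then (5.4) gives $\tau(i/b)=\Psi_{22}\cos h>0$. By (2.4),
$$\tau=bw\sin hw+o\big(|w|e^{h|\operatorname{Im}w|}\big).\tag{5.5}$$
So $\tau(i\eta)\to-\infty$ as $\eta\to\infty$, and there is a zero $i\nu$ with $\nu>1/b$.

For large $n$, Rouché's theorem gives exactly $2n+2$ zeros in the square $|\operatorname{Re}w|,|\operatorname{Im}w|<\xi_n/h$. We have found them all, and the $j$th test point lies in $(z_j,z_{j+1})$.

*Critical points.* With $\lambda=w^2$, Hadamard's factorization gives
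$$\frac{F_\lambda}F=\frac2{\lambda+\nu^2}-\frac1{\lambda+b^{-2}}+\sum_j\frac2{\lambda-z_j^2}.$$
The truncation to $j\le n$ has $n+1$ zeros, with at least one in each of the $n-1$ intervals $(z_j^2,z_{j+1}^2)$. By Hurwitz's theorem, the full sum has at most two zeros beyond one in each such interval. Now $F=1-A^2\lambda^2/4+\cdots$ by (2.5), and $F\to+\infty$ as $\lambda\downarrow-b^{-2}$. The two extra zeros are therefore $0$ and a point of $(-b^{-2},0)$.

Finally, $F\le1$ on the real axis, and $w_j$ maximizes $F$ on $(z_j,z_{j+1})$. If the first test succeeds, then $g_j\le\alpha_0+\psi$. If it fails, then $g_j<\pi/2\le\alpha_0+\psi$. In both cases (5.1) gives $g_j^2\le1.5h^2$. ∎

*Proof of Theorem 3.2.* The function $F$ has no zeros or critical points in $\mathcal Q$. Hence $\Gamma$ is a locally finite union of disjoint analytic arcs on which $F$ is strictly monotone.

By (5.5), $F=\sin^2hw+o(e^{2h|\operatorname{Im}w|})$, so $\Gamma$ lies in a strip. An unbounded arc would cross the lines $h\operatorname{Re}w=n\pi$ and $h\operatorname{Re}w=\xi_n$ for all large $n$. At these crossings $F$ would tend to $0$ and to $1$ respectively, contradicting monotonicity.

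An arc ends either in $\mathcal Q$, where $F=1$, or at a critical point on an axis. By Lemma 3.1 and the local form of $F$, the end where $F$ is smallest is $i\nu$ or some $w_j$ with $g_j>0$. Exactly one arc starts at each of these points. The other end lies in $\mathcal Q$, except for the single arc that ends at $i\eta_*$.

That arc cannot start at a point $w_j$. If it did, it would enclose with the axes a region on whose closure $F$ is analytic and on whose boundary $F$ is real. As in [5, Lemma 3.2], $F$ would be constant. So it starts at $i\nu$. ∎

*Proof of Theorem 3.3.* In $\Omega$, the function $\operatorname{Im}\beta$ vanishes only on $S_0$, and it changes sign there. It is positive near $0$. So it is positive in the unbounded component of $\Omega\setminus S_0$ and negative in the bounded one. In particular, $e^{2i\beta}$ has a simple pole at $i/b$ and is bounded away from that point.

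Along the positive axis and around the spines, $\beta$ is real and increasing, because $\operatorname{Im}\beta>0$ on the adjacent side. Since $\cos^2\beta=F$, it equals $(j-\frac12)\pi$ at $z_j$ and runs through $[j\pi-g_j,j\pi+g_j]$ around $S_j$. Its two values at a point of $S_j$ add up to $2j\pi$. On $[0,i\eta_0]$ we have $0<F\le1$, so $\beta$ is real there and $\beta(i\eta_0)=0$. Above $i\eta_0$, the function $e^{2i\beta}$ is real.

Map $\Omega$ conformally onto $\mathcal Q$ with $i\eta_0\mapsto0$ and $\infty\mapsto\infty$. The inverse map is continuous up to the boundary, by Carathéodory's theorem. Let $ic$ and $a$ be the images of $i/b$ and $0$.

By reflection in the imaginary axis, $e^{2i\beta}(c+iX)/(c-iX)$ extends to a bounded, zero-free analytic function in the upper half-plane. It is continuous and unimodular on $\mathbb R$, equals $1$ at $0$, and is not constant. It is therefore $e^{i\mu X}$ for some $\mu>0$. Rescale $X$ so that $\mu=2$. This gives the formula for $\beta$ in (3.1). The condition $\beta(a)=0$ gives $a<\pi/2$ and $c=a\cot a$. ∎

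By Section A.2, $\beta$ may be used as a conformal coordinate on the quadrant $\operatorname{Re}\beta,\operatorname{Im}\beta>0$. Near $I_j$ we use $t=\beta-j\pi=t_1+it_2$.

*Proof of Lemma 3.4.* Let $w=i\eta$ with $\eta\to\infty$. Iterating the Volterra equation for (2.3) gives $\Phi_{12},\Phi_{21}=O(e^{h\eta}/\eta)$, $\Phi_{22}=O(e^{h\eta}/\eta^2)$ and
$$e^{-h\eta}\Phi_{11}=1-\frac14\iint_{y'<y}\kappa(y)\kappa(y')e^{-\eta(y-y')}\,dy'\,dy+O(\eta^{-2})=1-\frac1{4\eta}\int_{x-h}^{x+h}\kappa^2+o(\eta^{-1}).$$
It follows that
$$\operatorname{Im}\beta=h\eta-\frac C\eta+o(\eta^{-1}),\qquad C=\frac{\cos\alpha(x)}b+\frac14\int_{x-h}^{x+h}\kappa^2.$$
Average over $x$, and use $\langle\kappa^2\rangle=\langle\varphi'^2+\alpha'^2\rangle\le2\langle\sin^2\alpha\rangle/b^2$. With (2.2), this gives
$$hC\le\frac{h^2}{b^2}+\Big\langle\frac{h\cos\alpha}b-\frac{h^2\cos^2\alpha}{b^2}\Big\rangle\le h^2+\frac54.$$
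If $X=iY$ is the image of $i\eta$, then (3.1) yields
$$h^2\eta^2=Y^2+2hC-2c+o(1).\tag{5.6}$$

The function $W(X)=h\sqrt{w^2+\eta_0^2}$ maps $\mathcal Q$ into $\mathcal Q$ and is imaginary on the imaginary axis. On the positive axis its imaginary part is bounded and vanishes outside the $I_j$. Reflection, the Herglotz representation and (5.6) give
$$W(X)=X+\frac{2X}\pi\int_0^\infty\frac{\operatorname{Im}W(T)}{T^2-X^2}\,dT.\tag{5.7}$$
In particular, $W(a)\ge a$ and $\operatorname{Im}W\ge\operatorname{Im}X$. Also $h^2\eta^2=W(a)^2+|W(iY)|^2$.

Taking $Y=c$ gives $h^2/b^2\ge a^2+c^2=a^2/\sin^2a\ge1+a^2/3$. By (2.2), $a\le\sqrt3h$. Letting $Y\to\infty$, and using (5.6) and $a^2+2c\ge2$, gives
$$\frac2\pi\int_0^\infty\operatorname{Im}W\,dT\le hC-c-\frac{a^2}2\le h^2+\frac14.\tag{5.8}$$

On $I_j$ we have $W(t)=W(-t)$, so $W(t)-\overline{W(-\bar t)}$ is imaginary there. Therefore
$$V(t)=\tfrac12\big(\operatorname{Im}W(t)+\operatorname{Im}W(-\bar t)\big)$$
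equals $\operatorname{Im}W$ on $I_j$ and has zero normal derivative there.

On the upper half-disc $|t|<\pi$ we have $V\ge t_2$, since $\operatorname{Im}X\ge\operatorname{Im}\beta$. On its semicircle, $t_2\ge\frac{\sqrt3}2\operatorname{Im}\sqrt{t^2-g_j^2}$. To see this, write $t=g_j\cosh u$ and note that $\cosh\operatorname{Re}u\ge2$. The maximum principle of Section A.3 now gives
$$\operatorname{Im}W\ge\tfrac{\sqrt3}2\sqrt{g_j^2-t^2}\quad\text{on }I_j.$$
Since $dT\ge dt$, (5.8) yields $\sum g_j^2\le(\pi^2+1)/(2\sqrt3)<\pi$. ∎

*Proof of Theorem 3.5.* *Step 1: boundary values.* The function $e^{i\pi p}$ is a root of the characteristic polynomial of $M$, so $p$ extends continuously to $\overline{\mathcal Q}$ in the variable $X$. The boundary has four kinds of points.

- For real $w$, $M$ is unitary, so $p$ is real.
- On $(0,i\eta_0)$, the real matrix $B$ has independent eigenvectors $v$ and $\bar v$. Hence $|e^{i\pi p}|^2=\det M=1$, and $p$ is real.
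- Above $i\eta_0$, the eigenvectors of $B$ are real. Hence $\operatorname{Re}p$ is a constant integer $n_0$.
- The two sides of a spine carry the two different eigenvectors of $B$. Hence $p(t)+p(-t)$ is a constant even integer, and $p(X_j)\in\mathbb Z$.

Until we know that $n_0=0$, put $Z=h(p-n_0)-X$.

By Lemma 2.2, the solution of (2.3) generated by $v$ satisfies $v(x+h)=e^{i\beta}(D/r)v(x-h)$ for all $x$. Take logarithms of norms and average over $x$. This gives $|\operatorname{Im}(\beta-hp)|\le\log\|D/r\|$, which is bounded for large $w$. So $\operatorname{Im}Z$ is bounded. Since $Z$ is imaginary on the imaginary axis,
$$Z(X)=\frac{2X}\pi\sum_j\int_{I_j}\frac{\operatorname{Im}Z(T)}{T^2-X^2}\,dT.\tag{5.9}$$

Suppose that there are no spines. Then $Z=0$ and $W=X$. The relation $h(1-n_0)=a\le\sqrt3h$ forces $n_0=0$ and $a=h$. Thus $p=\sqrt{1+w^2}$. But (2.5) gives
$$p=1+|K|w^2/(2\pi)+O(w^3).\tag{5.10}$$
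So $|K|=\pi$, and $K$ is a disc by the isoperimetric inequality. From now on we assume that there is a spine. The bound $\varepsilon\le0.009c$ follows from $h<\pi/2$ and $\xi_\ell\ge3\pi/2$.

*Step 2: a bound for $\operatorname{Im}Z$.* On $I_j$ we have $Z(t)+Z(-t)=2e(t)$, where
$$e(t)=\text{real constant}-\tfrac12\big(X(j\pi+t)+X(j\pi-t)\big).$$
In particular, $\operatorname{Im}Z$ is odd in $t$. By (A.4), $|e'(t)|\le\mu|t|$ with $\mu=3.73c/\xi_\ell^3$. By Lemma 3.1, $\mu g_j^2\le m$.

Let $\Lambda=\sup_{\mathcal Q}|\operatorname{Im}Z|$, which is also the supremum over the intervals $I_j$. Put $d_j=\pi-\max(g_{j-1},g_{j+1})$, with $g_0=0$. Lemma 3.4 and the Cauchy–Schwarz inequality give
$$g_j/d_j\le(\pi-1)^{-1/2}<0.684.$$

On the half-strip $0<t_1<d_j$, $t_2>0$, consider
$$V(t)=\tfrac12\big(\operatorname{Im}Z(t)-\operatorname{Im}Z(-\bar t)\big).$$
It vanishes on the left side and on $[g_j,d_j]$, and $|V|\le\Lambda$. On $(0,g_j)$ it equals $\operatorname{Im}Z$. There the real part of $Z(t)+\overline{Z(-\bar t)}$ is $2e$, so $\partial V/\partial t_2=e'$.

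The harmonic function $\operatorname{Im}\big(t\sqrt{t^2-g_j^2}-t^2\big)$ is nonnegative in the quadrant, because its boundary values are nonnegative and it vanishes at infinity. Its $t_2$-derivative on $(0,g_j)$ is $-2t_1$. Section A.3 therefore gives
$$|V|\le\frac\mu2\operatorname{Im}\Big(t\sqrt{t^2-g_j^2}-t^2\Big)+\frac{\Lambda t_1}{d_j}.$$
On $I_j$, with $u=|t|/g_j$, this implies $|\operatorname{Im}Z|\le\frac m2u\sqrt{1-u^2}+0.684\Lambda u$.

The maximum of $u\sqrt{1-u^2}/(1-0.684u)$ on $[0,1]$ is less than $1.1$. So $\Lambda\le0.55m$ and $0.684\Lambda\le0.38m$. Integrating gives
$$\int_{-g_j}^{g_j}|\operatorname{Im}Z|\,dt\le0.72\,mg_j,\qquad\int_{-g_j}^{g_j}\frac{|\operatorname{Im}Z|}{|t|}\,dt\le1.55\,m.$$
Because $\operatorname{Im}Z$ is odd, every bounded function $f\ge0$ satisfies
$$\Big|\int_{-g_j}^{g_j}f\operatorname{Im}Z\,dt\Big|\le0.36\,mg_j\sup f.\tag{5.11}$$

*Step 3: the value at $X_\ell$.* Since $\operatorname{Im}Z=O(|t|)$, formula (5.9) holds at $X=X_\ell$. We use the bounds of Section A.2.

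On $I_\ell$ we have $|T-X_\ell|\ge|t|$. The factor $\frac{2X_\ell}{T+X_\ell}\frac{dT}{dt}$ is at most $1.26\cdot1.13$ for $t<0$ and at most $1.05$ for $t>0$. The mean of these two numbers is below $1.24$. So $I_\ell$ contributes at most $1.24\cdot1.55m/\pi<0.62m$.

On $I_{\ell+n}$ we have $T-X_\ell\ge(n-\frac12)\pi$ and $dT/dt\le1.03$. By (5.11) and Lemma 3.4, these intervals contribute at most
$$\frac{0.72\cdot1.03\,m}{\pi^2}\sum_{n\ge1}\frac{g_{\ell+n}}{2n-1}\le\frac{0.72\cdot1.03\,m}{\pi^2}\sqrt{\frac{\pi^3}8}<0.15m.$$
This proves the first bound in (3.3).

*Step 4: the values at $a$.* On $I_j$, (A.3) gives
$$\frac1{T^2-a^2}\frac{dT}{dt}\le\frac{0.156}{j^2},\qquad\frac{2a^2}{T^2-a^2}\le0.68.$$
Moreover, $\sum_{j\ge\ell}g_jj^{-2}\le1.85\,\ell^{-3/2}$ by Cauchy–Schwarz, and $\xi_\ell\le4.72\,\ell$. Hence (5.9) and (5.11) give
$$\xi_\ell\frac{|Z(a)|}a\le\frac{0.72\cdot0.156\cdot1.85\cdot4.72}\pi\,m<0.32m.$$
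The kernel for $Z'(a)-Z(a)/a$ has the additional factor $2a^2/(T^2-a^2)$. This completes (3.3).

Now $h(1-n_0)=a+Z(a)$ lies strictly between $0$ and $2h$, so $n_0=0$. Finally, (5.10) shows that $d\beta/dp=\pi\rho$ at $X=a$. There $d\beta/dX=1-a^{-1}\sin a\cos a$ and $dp/dX=(1+Z'(a))/h$. This proves (3.2). ∎

### 5.3 Proofs: Densities of non-circular floating bodies

*Proof of Theorem 4.1.* Take $j=\ell$ and $k=p(X_\ell)$. Since $X_\ell=a\zeta_\ell(a)$,
$$hk=a\zeta_\ell(a)+Z(X_\ell).$$
We have $d\log\varrho/d\log H\ge2$. Therefore (3.2) and (3.3) give
$$|\log(h/a)|\le1.01\,\varepsilon,\qquad|\log(h_\rho/a)|\le0.35\,\varepsilon.$$
By (A.1), the derivatives of $\log\zeta_\ell$ and of $\log(H\zeta_\ell)$ with respect to $\log H$ are at most $1$ in modulus. Thus
$$\begin{aligned}h|k-\zeta_\ell(h)|&\le0.77m+1.01\,\xi_\ell\varepsilon,\\ h|k-\zeta_\ell(a)|&\le0.77m+\xi_\ell\varepsilon,\\ h|\zeta_\ell(a)-\zeta_\ell(h_\rho)|&\le0.36\,\xi_\ell\varepsilon.\end{aligned}$$
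For both $H=h$ and $H=h_\rho$ we obtain $|k-\zeta_\ell(H)|\le1.21m/h$.

Since $\varepsilon\le0.009c$ and $|d(H\cot H)/d\log H|\le\pi^2/4$, we have $h\le1.013H$ and $c\le1.024H\cot H$. Hence
$$|k-\zeta_\ell(H)|\le1.21\cdot5.6\cdot1.04\cdot(2/\pi)^3\,\delta_\ell(H)<2\delta_\ell(H).\qquad∎$$

*Proof of Theorem 4.2.* The letters $\varepsilon,d,m,\mu,\nu,\chi$ are given new meanings in this proof. All implied constants are absolute. By (A.2), we may assume that $k\ge2j+2$. For a parameter $h\in(0,\pi/2)$, put
$$y=kx,\qquad d=k^{-2},\qquad\omega=(\cot h)/k.$$
We treat $(d,\omega)$ as a point of the compact set $[0,\frac1{16}]\times[0,1]$.

*Step 1: the curves.* For $|\varepsilon|\le\varepsilon_0$, the implicit function theorem gives a number $\lambda$ near $1$ and an even $2\pi$-periodic function $u(y)$, with mean zero and first harmonic $\varepsilon\cos y$, such that
$$u''+\lambda u+\tfrac d2(3u^2+u^3)=\text{const}.$$
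It also gives a small periodic function $\chi$ with mean zero such that
$$\chi'=\frac S{\langle S\rangle}-1-u,\qquad S=\cos(\sqrt d\,\chi)+\omega\,\frac{\sin(\sqrt d\,\chi)}{\sqrt d}.$$
Here the linearization $\partial_y-\omega$ is invertible on functions with mean zero. Both $u$ and $\chi$ depend analytically on $(\varepsilon,d,\omega)$, and by compactness $\varepsilon_0$ is absolute.

Set $\kappa=1+u(kx)$, $\alpha=h+\chi(kx)/k$ and $b=\langle\sin\alpha\rangle$. For suitable constants $\mu,\nu$,
$$\kappa''+\tfrac12\kappa^3-\nu\kappa+\mu=0,\qquad\alpha'=b^{-1}\sin\alpha-\kappa.$$
The curve $\gamma$ with curvature $\kappa$ has $k$-fold symmetry, so it is closed; place its centre at $0$. It is analytic and strictly convex, and it is not a circle if $\varepsilon\ne0$.

*Step 2: $\tilde\kappa=\kappa+2\alpha'$ is a translate of $\kappa$.* Differentiation shows that
$$L=\kappa'\cos\alpha-\big(\tfrac12\kappa^2-\nu+b^{-2}\big)\sin\alpha+\kappa/b-\mu b$$
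satisfies $L'=b^{-1}L\cos\alpha$. For small $\varepsilon$ we have $\langle\cos\alpha\rangle\ne0$, so periodicity forces $L=0$. By analyticity this holds for all $|\varepsilon|\le\varepsilon_0$. Eliminating $\kappa$ gives
$$\alpha''\cos\alpha+\Big(\frac{\alpha'^2}2+\frac{\sin^2\alpha}{2b^2}-\nu\Big)\sin\alpha+\mu b=0.$$
This equation is reversible, and it is regular at a minimum point $x_0$ of $\alpha$. So the analytic function $\alpha$ is even about $x_0$. It follows that $\tilde\kappa(x)=\kappa(2x_0-x)=\kappa(x-2x_0)$. Write $\tilde\kappa=1+u(y+2\phi)$.

*Step 3: the phase.* The number $e^{2i\phi}$ is the ratio of the first Fourier coefficients of $u+2\chi'$ and $u$. It is analytic in $(\varepsilon,d,\omega)$ and even in $\varepsilon$.

If $d=0$, or in the limit $\varepsilon\to0$, the equation for $\chi$ becomes $\chi'=\omega\chi-u$, which gives $\cot\phi=\omega$. If $\omega=0$, then $\chi$ is odd, so the ratio is real and $\cot\phi=0$. Hence
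$$\cot\phi=\omega\big(1+\varepsilon^2d\,Q(\varepsilon,d,\omega)\big)$$
with $Q$ analytic.

To find $Q$ at $\varepsilon=0$, use $\tilde\kappa+\kappa=2b^{-1}\sin\alpha$ and $\tilde\kappa-\kappa=2\alpha'$. For the Fourier coefficients in $y$ these give
$$(\sin\alpha)_m\sin m\phi=bkm\,\alpha_m\cos m\phi.$$
After a shift, $\alpha=h+A_1\cos y+A_2\cos2y+O(\varepsilon^3)$, with $A_1^2\sim\varepsilon^2d/(1+\omega^2)$. To second order, $b=(1-A_1^2/4)\sin h$. The equation for $m=2$ gives $A_2=\omega A_1^2/(4k)$. The equation for $m=1$ then gives $\cot\phi=\omega(1+(1-d)A_1^2/8)$. Thus
$$Q(0,d,\omega)=\frac{1-d}{8(1+\omega^2)}.$$
After reducing $\varepsilon_0$, we have $Q\asymp1$.

*Step 4: floating.* Suppose that $kh\equiv\phi\pmod\pi$, that is,
$$k\tan h\cot kh-1=\varepsilon^2d\,Q.\tag{5.12}$$
Then $\tilde\kappa(x)=\kappa(x+2h)$. Since $\langle\alpha\rangle=h$, integration gives $\theta(x+2h)=\theta(x)+2\alpha(x)$.

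The function $\gamma(x+2h)-\gamma(x)-2be^{i(\theta+\alpha)}$ has derivative zero, and it vanishes by symmetry. So the chords have constant length and their midpoints move along them. The computation in the proof of Lemma 2.1 shows that the caps have constant area and that their centroids are $\text{const}-iRe^{i(\theta+\alpha)}$. The constant is zero by symmetry. Hence the body floats in every position with perimetral density $h/\pi$.

Let $h_*$ solve $\zeta_j(h_*)=k$, so that $k\sin h_*>2.8$ by (A.1). At $h_*$ the left side of (5.12) vanishes and has derivative $-(k^2-1)\tan h_*$. The derivative remains comparable to this on $|h-h_*|\le k^{-4}\cot h_*$. The $h$-derivative of the right side is $O(\varepsilon^2/k)$. So, for $\varepsilon$ below an absolute constant, (5.12) has a continuous solution $h(\varepsilon)$ with
$$h_*-h(\varepsilon)\asymp\varepsilon^2k^{-4}\cot h_*.\tag{5.13}$$

*Step 5: the density.* Write $\gamma=\sum_m\gamma_me^{i(1+km)x}$. Then $|K|=\pi\sum(1+km)|\gamma_m|^2$. A cap is a sector minus a triangle, and averaging their areas over $x$ gives
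$$2|K|\big(\rho-\varrho(h)\big)=\sum_m|\gamma_m|^2\big[(1+km)\sin2h-\sin(2h+2m\phi)\big].$$
For fixed $k$ and $h$, regard the right side as a function $G(\varepsilon)$, whether or not (5.12) holds. It is even, and its term $m=0$ vanishes.

Let $\mathcal U$ be the primitive of $u$ with mean zero. We may take $\gamma'=e^{ix+i\mathcal U(y)/k}$. For $m\ne0$ it follows that
$$|\gamma_m|^2=k^{-4}m^{-2}|\mathcal U_m|^2+O(k^{-5}),$$
with rapid decay in $m$. The leading term is even in $m$. The part of the bracket that is even in $m$ is $O(\sin2h)$. The odd part is $O(k|m|\sin2h)$, because $\phi-\pi/2=O(\omega)$ and $\omega=O(k\sin2h)$.

Hence $G=O(k^{-4}\sin2h)$. The same bound holds for its fourth derivative in $\varepsilon$, since differentiation introduces only powers of $m$ and preserves the factor $\omega$.

Only $m=\pm1$ contribute to the coefficient of $\varepsilon^2$. For these, $|\gamma_{\pm1}|^2\sim\varepsilon^2/(4k^2(1\pm k)^2)$. With $\tan\phi=k\tan h$, the brackets equal
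$$\pm(1\pm k)^2\,\frac{k\tan^2h\,\sin2h}{1+k^2\tan^2h}.$$
The two contributions cancel. So $G=O(\varepsilon^4k^{-4}\sin2h)$, and $h_\rho-h=O(\varepsilon^4k^{-4}\cot h)$. Therefore (5.13) also holds for $h_\rho$ when $\varepsilon$ is below an absolute constant.

By (A.1), the hypothesis of the theorem implies $0<h_*-H=O(c_0k^{-4}\cot h_*)$. If $c_0$ is small enough, the intermediate value theorem gives both assertions. ∎

*Proof of Corollary 4.3.* Fix $j$ and $k$ in (4.1). By (A.2), $k\ge2j+2$ and $|\zeta_j-k|<0.05$. By (A.1), $H$ varies on this range by a factor less than $1.03$, and
$$\Big|\frac{d\varrho}{d\zeta_j}\Big|\le\frac{16H\sin^2H}{7\pi\zeta_j}.$$
The values of $\zeta_j$ allowed by (4.1) lie in an interval of length $4\sup\delta_j$. Use $H\le\xi_j/\zeta_j$ and $\sin H\cos H\le\frac12$. The corresponding densities then have measure at most
$$1.061\cdot\frac{4\pi^2}7\,(k-0.05)^{-4}\le6.3\,k^{-4}.$$
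Since $\sum_{j\ge1}\sum_{k\ge2j+2}k^{-4}<0.0115$, the set $\mathcal N$ has outer measure less than $0.075$.

For $H\le H_0$, keeping the factor $\sin H$ improves the bound to $O(H_0k^{-4})$. Only pairs with $k\ge4/H_0$ and $j\le kH_0$ occur, so the total is $O(H_0^4)$. Theorem 4.2 with $j=1$ gives a lower bound of the same order. Since $\varrho(H_0)\asymp H_0^3$, the exponent $4/3$ follows.

Finally, for each $k\ge2j+2$, Theorem 4.2 provides an open interval of values of $H$ with an endpoint in $(j\pi/k,\xi_j/k)$. These endpoints are dense in $(0,\pi/2)$. ∎

*Proof of Corollary 4.4.* We have
$$\zeta_j=\frac{(2j+1)q}{2n}-\omega_j,\qquad\omega_j=\frac1H\arctan\frac{\cot H}{\zeta_j}.$$
The first term belongs to $n^{-1}\mathbb Z$, so the distance from $\zeta_j$ to $\mathbb Z$ is at least $\min(\omega_j,\,1/n-\omega_j)$. By (A.1),
$$0.98\,\frac{\cot H}{\xi_j}\le\omega_j\le\frac{\cot H}{4.49}.$$
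The lower bound exceeds $2\delta_j$. The upper bound and (4.2) give $1/n-\omega_j>2\delta_j$. So (4.1) fails for every $j$ and $k$. ∎

## 6. Examples

### 6.1 The disc

Here $\kappa=1$, $\alpha=a=h$, $b=\sin h$ and $p=\sqrt{1+w^2}$. One finds
$$\tau=\cos h\cos hp+p\sin h\sin hp,\qquad\beta=hp-\arctan(p\tan h).$$
Thus $\zeta_j(h)$ is the value of $p$ at the $j$th degenerate spine. The equation $\zeta_j(h)=k$ is the bifurcation condition $\tan kh=k\tan h$ of [14, 15]. Theorem 4.1 shows that this condition holds approximately for every non-circular convex solution, whether or not it is close to a disc.

### 6.2 Rational perimetral densities

Let $\sigma=(N-1)/(2N)$ with $N\ge2$, and take $n=N-1$. Then $n\cot H=(N-1)\tan(\pi/2N)<2$, so the left side of (4.2) is less than $0.82$. The disc is therefore the only convex solution for
$$\sigma=\tfrac14,\ \tfrac13,\ \tfrac38,\ \tfrac25,\ \tfrac5{12},\ \tfrac37,\ \tfrac7{16},\ \tfrac49,\ \dots$$
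The remaining fractions below $1/2$ with denominator at most $8$ also satisfy (4.2):

| $n/q$ | $2/10$ | $1/6$ | $2/14$ | $4/14$ | $1/8$ |
|---|---|---|---|---|---|
| left side of (4.2) | $0.694$ | $0.421$ | $0.987$ | $0.901$ | $0.565$ |

This recovers all the rigid perimetral densities listed in the Introduction, and it removes the symmetry assumption from [3]. Rationality alone does not imply rigidity, since the intervals of Theorem 4.2 contain a dense set of rational values of $\sigma$.

### 6.3 Explicit densities

Each fraction in Section 6.2 gives a density $\varrho(\pi n/q)$ at which Ulam's question has a positive answer. For instance, a convex log of density
$$\frac14-\frac1{2\pi}\qquad\text{or}\qquad\frac13-\frac{\sqrt3}{4\pi}$$
that floats in every position has a circular cross-section.

## Appendix

### A.1 The functions $\zeta_j$

Since $H\zeta_j\ge\pi+\arctan(H\zeta_j)$, we have $H\zeta_j\ge4.49$. Hence $P=\cos^2H+\zeta_j^2\sin^2H$ exceeds $8$. Implicit differentiation then gives
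$$4.49\le H\zeta_j<\xi_j,\qquad-\frac{d\log\zeta_j}{d\log H}=\frac{P-1}{P-H^{-1}\sin H\cos H}\in\big[\tfrac78,1\big].\tag{A.1}$$
Next,
$$H(\zeta_j-2j-1)=(2j+1)\big(\tfrac\pi2-H\big)-\arctan\frac{\cot H}{\zeta_j}\ge2\big(\tfrac\pi2-H\big),$$
whereas $2H\delta_j\le0.3(\frac\pi2-H)$. Also $H^2\cot H<0.65$. Therefore
$$\zeta_j-2\delta_j>2j+1,\qquad2\delta_j<0.05.\tag{A.2}$$

### A.2 The inverse of (3.1)

For $\operatorname{Re}\beta>0$, the map $X\mapsto\beta+\arctan(X/c)$ sends the half-plane $\operatorname{Re}X>\frac12\operatorname{Re}\beta$ into a compact subset of itself. Its unique fixed point $X(\beta)$ is an analytic inverse of (3.1). It satisfies $\operatorname{Im}X\ge\operatorname{Im}\beta$ when $\operatorname{Im}\beta\ge0$.

Now let $\beta$ be real, with $y=\beta+\pi/2\ge\pi$. Then $y=X+\arctan(c/X)$, so $X\ge2.79$ and $y-c/X\le X\le y$. Using $c<1$ and $2\le a^2+2c\le\pi^2/4$, we obtain
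$$X^2-c+c^2\ge y^2-2.13,\qquad X^2-a^2\ge y^2-2.6.\tag{A.3}$$
The derivative $X'=1+c/(X^2-c+c^2)$ is at least $1$. It is at most $1.13$, $1.05$ and $1.03$ for $y\ge\pi$, $y\ge3\pi/2$ and $y\ge2\pi$ respectively. On $I_j$ we have $T\ge\xi_j-1.93$, and so $2X_j/(T+X_j)\le1.26$.

Finally, let $X_\pm=X(j\pi\pm t)$ with $0\le t\le\pi/2$. Then $X_++X_-\le2\xi_j$ and $X_+-X_-\le2.18t$. By (A.3),
$$\prod_\pm(X_\pm^2-c+c^2)\ge\big(\tfrac49-0.096\big)\big(\tfrac{16}9-0.096\big)\xi_j^4\ge0.585\,\xi_j^4.$$
Consequently
$$\tfrac12|X_-'-X_+'|=\frac{c\,(X_+^2-X_-^2)}{2\prod_\pm(X_\pm^2-c+c^2)}\le\frac{3.73\,c\,t}{\xi_j^3}.\tag{A.4}$$

### A.3 A maximum principle

Consider an upper half-disc, or a half-strip $0<t_1<d$, $t_2>0$ with $d\le\pi$. Let $V$ be bounded and harmonic there, continuous up to the boundary, and smooth up to an open interval $I$ of the base. If $\partial V/\partial t_2\le0$ on $I$ and $V\ge0$ on the rest of the boundary, then $V\ge0$.

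Indeed, Hopf's lemma excludes a negative minimum on $I$. In the half-strip, first add a small positive multiple of $\cos(t_1/4)\cosh(t_2/4)$, so that the minimum is attained. In both applications above, smoothness on $I$ follows from Schwarz reflection.
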